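\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\dF}{d_{\F}}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Reeb flows transverse to $C^0$ foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a co-oriented $C^0$ foliation of a closed, oriented 3-manifold has no invariant transverse measure if and only if, after an arbitrarily small isotopy, it is transverse to the Reeb flows of contact structures approximating it. No isotopy is needed when the tangent plane field is uniquely integrable, in particular for $C^1$ foliations. In general it cannot be omitted, even if an exact 2-form is positive on the leaves. This extends a theorem of Zung for $C^2$ foliations and answers questions of Zung and Massoni. It follows that every manifold other than $S^1\times S^2$ with a co-oriented taut foliation carries a hypertight contact structure, as conjectured by Colin and Honda.
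\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected, oriented 3-manifold. Eliashberg and Thurston \cite{ET} showed that the tangent plane field of a co-oriented $C^2$ foliation of $M$ without sphere leaves is a uniform limit of contact structures of either sign. Bowden \cite{Bow} and Kazez--Roberts \cite{KR} extended this to \emph{$C^0$ foliations}, meaning those whose leaves are $C^1$ and tangent to a continuous plane field. By a theorem of Calegari \cite{Cal}, every topological foliation of $M$ is isotopic to one of these.

These results give no information about Reeb dynamics. Colin and Honda asked which foliations are transverse to a Reeb flow. They also conjectured that a manifold with a taut foliation carries a \emph{hypertight} contact structure, one admitting a Reeb flow without contractible closed orbits \cite[Question 1.4, Conjecture 1.5]{CH05}. Zung \cite{Zun} proved that a $C^2$ foliation can be perturbed to a contact structure with transverse Reeb flow exactly when it has no invariant transverse measure, and deduced the conjecture for $C^2$ foliations.

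The $C^2$ hypothesis is a serious restriction. Foliations built from branched surfaces \cite{Li} or from pairs of contact structures \cite{Mas24} come with no transverse regularity, and weak foliations of Anosov flows are usually not $C^2$. Zung asked whether his theorem holds for foliations with smooth leaves that are transversely $C^1$ or $C^0$. Massoni \cite[\S1.1.3]{Mas24} left open the case of \emph{hypertaut} $C^0$ foliations, those on which some exact 2-form is positive; see \cite{Mas26} for a recent survey. We settle these questions.

A \emph{Liouville pair} consists of a positive contact form $\alpha_+$ and a negative contact form $\alpha_-$ such that $d(e^s\alpha_++e^{-s}\alpha_-)$ is symplectic on $\R\times M$.

\begin{thm}\label{thm:main}
For a co-oriented $C^0$ foliation $\F$ of $M$, the following are equivalent.
\begin{enumerate}
\item $\F$ has no invariant transverse measure.
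\item Some $C^0$ foliation homeomorphic to $\F$ is transverse to a Reeb flow.
\item For every $\eps>0$ there are a $C^0$ foliation $\F'$, obtained from $\F$ by a topological isotopy moving points less than $\eps$, and a Liouville pair $\alpha_\pm$ with the following properties. Both Reeb flows are transverse to $\F'$, and the plane fields $T\F'$, $\ker\alpha_+$ and $\ker\alpha_-$ are $\eps$-close to $T\F$.
\end{enumerate}
\end{thm}

We call $T\F$ \emph{uniquely integrable} if every Lipschitz path that is almost everywhere tangent to $T\F$ lies in a leaf. This holds if $\F$ is $C^1$, or if $T\F$ is Lipschitz.

\begin{thm}\label{thm:unique}
If $T\F$ is uniquely integrable, then one can take $\F'=\F$ in Theorem~\ref{thm:main}.
\end{thm}

Without some such hypothesis the isotopy is necessary. One reason is already known: a closed surface can be tangent to $T\F$ without being a leaf (Example~\ref{ex:phantom}). Hypertautness excludes such surfaces, but it is still not enough.

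\begin{thm}\label{thm:counter}
There are a hypertaut $C^0$ foliation $\F$ of a closed 3-manifold and a $C^0$ neighbourhood of $T\F$ in which no positive contact structure has a Reeb flow transverse to $\F$.
\end{thm}

The isotopy does no harm in applications.

\begin{cor}\label{cor:approx}
A co-oriented $C^0$ foliation without invariant transverse measures is a uniform limit of hypertight contact structures of either sign, and these can be chosen to come from Liouville pairs. This applies to all hypertaut $C^0$ foliations, and to all co-oriented taut $C^0$ foliations of rational homology spheres.
\end{cor}

\begin{proof}
The foliation $\F'$ has no compact leaf, hence no Reeb component. Its closed transversals are therefore not contractible, by Novikov's theorem \cite{Nov,Sol}. Hypertaut foliations have no invariant transverse measure by Stokes' theorem (Section~\ref{sec:measures}). An invariant transverse measure of a taut foliation defines a class in $H^1(M;\R)$, and this class is positive on a closed transversal meeting its support.
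\end{proof}

\begin{cor}\label{cor:CH}
If $M\not\cong S^1\times S^2$ has a co-oriented taut topological foliation, then $M$ carries a hypertight contact structure.
\end{cor}

\begin{proof}
If $b_1(M)=0$, apply Corollary~\ref{cor:approx} after Calegari's isotopy. If $b_1(M)>0$, we conclude as in \cite{Zun}: the manifold $M$ is irreducible, and every closed, oriented, irreducible 3-manifold with $b_1>0$ carries a hypertight contact structure \cite[Theorem 3.14]{CH18}.
\end{proof}

Like \cite{ET,Zun}, we combine a transverse measure $\tau$ and a leafwise 1-form $\beta$ into a contact form $\beta+K\tau$. Zung finds $\tau$ first, using the theorem of Deroin and Kleptsyn \cite{DK} on contraction of holonomy along leafwise Brownian paths, and then reads off $\beta$ from $\tau$. That route needs differentiable holonomy.

We make the choices in the opposite order. Sullivan's duality \cite{Sul} provides a leafwise Liouville form $\beta$. The contact condition then asks only that $\tau$ expand more slowly than leafwise area along the Liouville flow. Since the leaves are surfaces, $\beta$ can be adjusted so that the backward Liouville flow stretches them very little, and a geometric series then produces $\tau$. This measure may be singular, so we use it to define a new smooth structure on $M$, in which $\tau$ is a Lipschitz 1-form. The isotopy in Theorem~\ref{thm:main} compares the two smooth structures.

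Making holonomy Lipschitz by summing translates of a measure is an idea of Deroin, Kleptsyn and Navas \cite{DKN}. Smoothings of conjugacies with control on tangent planes were obtained for $C^1$ foliations by Bowden and Massoni \cite{BM}. For $C^2$ foliations Zung's perturbation is a linear deformation of $T\F$. We claim only approximation.

\section{Examples}

\begin{ex}[slow expansion suffices]\label{ex:model}
Foliate $\R^3$ by horizontal planes, and put $\beta=e^x\,dy$ and $\tau=e^{\lambda x}\,dz$. The leafwise Liouville field of $\beta$ is $\partial_x$. It expands leafwise area at rate $1$ and the transverse measure $\tau$ at rate $\lambda$. For $\alpha=\beta+K\tau$ with $K>0$,
\[
\alpha\wedge d\alpha=K(1-\lambda)e^{(1+\lambda)x}\,dx\wedge dy\wedge dz ,
\]
and $d\alpha$ is positive on the leaves. So $\alpha$ is a positive contact form with transverse Reeb flow whenever $\lambda<1$. The case $\lambda=-1$ is the Anosov model of \cite{Zun}.
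\end{ex}

\begin{ex}[changing the smooth structure]
Take $\lambda>1$ in Example~\ref{ex:model} and divide by $(x,y,z)\mapsto(x+1,e^{-1}y,e^{-\lambda}z)$. Every smooth transverse measure of full support expands at average rate $\lambda$ along the closed orbit $y=z=0$, so none of them works with this $\beta$. Now put $z'=\operatorname{sign}(z)|z|^{1/(2\lambda)}$. The measure $e^{x/2}dz'$ descends to the quotient and expands at rate $1/2$. It is smooth if we use $z'$ as the transverse coordinate.
\end{ex}

\begin{ex}[a tangent surface that is not a leaf]\label{ex:phantom}
Let $B$ be a closed surface of genus two. Map $\pi_1(B)$ onto a free group of rank two, acting on $S^1=\R/\Z$ by an irrational rotation and by a diffeomorphism that is not a rotation. The suspension is a smooth foliation of $B\times S^1$ with no invariant transverse measure. Take its image $\F$ under $(y,z)\mapsto(y,\kappa(z))$, where $\kappa$ is a smooth homeomorphism with $\kappa(0)=\kappa'(0)=0$. Then $\F$ has smooth leaves and a continuous tangent plane field, and $B\times\{0\}$ is tangent to $T\F$. By Stokes' theorem no Reeb flow is transverse to $\F$. Such surfaces were studied in \cite{CKR}; see also \cite[\S4.2]{Mas24}.
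\end{ex}

\section{Preliminaries}

\subsection{Boxes and leafwise smoothness}
Let $\F$ be a co-oriented $C^0$ foliation, with leaves oriented by the orientation of $M$ and the co-orientation. Fix a smooth vector field $V$ positively transverse to $T\F$.

A \emph{box} is an open set with smooth coordinates $(x,z)\in\R^2\times\R$ in which $V=\partial_z$, of the form
\[
U=\{(x,z(x,t)) : x\in D,\ 0<t<\ell\}.
\]
Here $D$ is a disc centred at $0$, the function $z(x,t)$ is continuous and strictly increasing in $t$, and the graphs of the functions $z(\cdot,t)$ are the plaques. We always assume that $U$ is relatively compact in a larger box with the same coordinates. In a box, $T\F$ is the kernel of
\[
\theta=dz-a,\qquad a=a_1\,dx^1+a_2\,dx^2,
\]
where the $a_j$ are continuous. Changes of coordinates between boxes have the local form
\[
x'=x'(x),\qquad z'=z+c(x),\qquad t'=t'(t),
\]
with $x'$ and $c$ smooth and $t'$ an increasing homeomorphism.

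Thus the coordinates $x$ give the leaves smooth structures. Write $C^k_\F$ for the functions whose $x$-derivatives of order at most $k$, taken at fixed $t$, exist and are continuous in $(x,t)$. We use the same notation for leafwise tensors, and we write $\dF$ for the leafwise differential. Smooth functions on $M$ lie in $C^1_\F$, and there are $C^\infty_\F$ partitions of unity. A $C^\infty_\F$ vector field generates a continuous flow on $M$ whose leafwise derivative is continuous. A $C^\infty_\F$ metric makes the leaves complete surfaces of uniformly bounded geometry.

\subsection{Contact forms}
Contact forms are smooth. The Reeb field of $\alpha$ spans the kernel of $d\alpha$, so it is transverse to $\F$ exactly when $d\alpha$ is nowhere zero on $T\F$. A positive contact form $\alpha_+$ and a negative contact form $\alpha_-$ are a Liouville pair if
\begin{equation}\label{eq:pair}
e^{2s}\alpha_+\wedge d\alpha_+-e^{-2s}\alpha_-\wedge d\alpha_-+\alpha_+\wedge d\alpha_--\alpha_-\wedge d\alpha_+>0\quad\text{for all }s\in\R .
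\end{equation}

\subsection{Transverse measures}\label{sec:measures}
By a \emph{transverse measure} we mean a locally finite measure on each orbit of $V$. In a box it is a family of measures $\tau_x$ on the $t$-interval. It is \emph{invariant} if it is nonzero and $\tau_x$ is independent of $x$ in every box. The existence of an invariant transverse measure depends only on the homeomorphism type of $\F$.

Integrating 2-forms over plaques, and then against an invariant transverse measure, gives a closed current \cite{RS}. So in the presence of such a measure no exact 2-form is nowhere zero on $T\F$. This proves that (2) implies (1) in Theorem~\ref{thm:main}.

The next lemma is the leafwise version of Sullivan's converse \cite{Sul}.

\begin{lem}\label{lem:sullivan}
If $\F$ has no invariant transverse measure, there is a leafwise 1-form $\beta$ of class $C^\infty_\F$ with $\dF\beta>0$.
\end{lem}

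\begin{proof}
Otherwise the Hahn--Banach theorem gives a nonzero positive functional on continuous leafwise 2-forms that vanishes on every $\dF\beta$. In a box it has the form $w\,dx^1\wedge dx^2\mapsto\int w\,dm$ for a measure $m$ with $\partial m/\partial x^1=\partial m/\partial x^2=0$. Hence $m=dx\otimes\nu$. The measures $\nu$ agree on overlaps and define an invariant transverse measure.
\end{proof}

\subsection{Growth of cocycles}\label{sec:cocycle}
We use Oseledets' theorem and the following form of the subadditive ergodic theorem \cite{Sch}. If $A_s$ is a continuous linear cocycle over a continuous flow on a compact metric space, then $\lim_{s\to\infty}s^{-1}\log\max\|A_s\|$ is the supremum of the top Lyapunov exponents of the ergodic invariant probability measures.

\section{Existence of transverse Reeb flows}

Throughout this section $\F$ has no invariant transverse measure. Let $\beta$ be as in Lemma~\ref{lem:sullivan} and put $\omega=\dF\beta$. The \emph{Liouville field} $X$ is the leafwise vector field with $\iota_X\omega=\beta$. Its flow $\phi_s$ satisfies $\phi_s^*\omega=e^s\omega$. Fix a $C^\infty_\F$ metric with area form $\omega$. The letter $C$ denotes constants that may change from line to line.

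\subsection{Weakening the saddles}
Only the saddles of $X$ can make the backward flow stretch the leaves exponentially. We weaken them with a logarithmic cutoff, a standard device for Liouville fields (see \cite{CE}). A global formula lets us avoid any genericity assumption.

\begin{lem}\label{lem:saddle}
After adding $\dF H$ to $\beta$ for some $H\in C^\infty_\F$, the eigenvalues of the leafwise linearization of $X$ at each of its zeros have real part at least $-1/10$.
\end{lem}

\begin{proof}
Adding $\dF H$ replaces $X$ by $X+X_H$, where $\iota_{X_H}\omega=\dF H$. Let $A=\nabla X$ be the leafwise covariant derivative, which has trace $1$. Put $\Delta=\det A$ and $B=A-\frac12$.

Where $\Delta<0$, the eigenvalues of $B$ are $\pm\mu$ with $\mu=(\frac14-\Delta)^{1/2}>\frac12$. Let $Z\subset M$ be the compact set where $\Delta<0$ and $\mu\ge0.55$. Choose a smooth function $\rho$ of $\Delta$ with $0\le\rho<1$, which vanishes outside $Z$ and satisfies
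\[
0.55\le(1-\rho)\mu\le0.6\quad\text{on }Z .
\]

Let $Q=\omega(X,AX)$. We have $A^2=A-\Delta$ and $\omega(X,Av)=\omega((1-A)X,v)$, so for unit vectors $v$,
\begin{align*}
\dF Q(v)&=\omega(Av,AX)+\omega(X,A^2v)+O(|X|^2)\\
&=\omega\big((1-A-2\Delta)X,v\big)+O(|X|^2).
\end{align*}
On $Z$ we have $1-A=\Delta A^{-1}$, so this says that $X_Q=-2\Delta\,BA^{-1}X+O(|X|^2)$.

Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For large $n$ set
\[
\vartheta=\rho\cdot\chi\Big(\frac{\log|X|}{n}\Big),\qquad H=\frac{\vartheta\,Q}{2\Delta}.
\]
The second factor of $\vartheta$ equals $1$ near the zeros of $X$, so $H\in C^\infty_\F$. The differential of that factor is $O(1/(n|X|))$. The support of $H$ lies in $Z\cap\{|X|\le e^{-n}\}$, and on this set
\[
X+X_H=(A-\vartheta B)A^{-1}X+O(|X|^2)+O(|X|/n),
\]
with constants independent of $n$. Since $0\le\vartheta\le\rho$, the eigenvalues $\frac12\pm(1-\vartheta)\mu$ of $A-\vartheta B$ have absolute value at least $0.05$. So the first term has norm at least $|X|/C$, and for large $n$ the field $X+X_H$ has the same zeros as $X$.

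Near a zero the last error term is absent, so the new linearization is $A-\rho B$. If $\Delta\ge0$, its eigenvalues have nonnegative real part. If $\Delta<0$, they are $\frac12\pm(1-\rho)\mu\ge-1/10$.
\end{proof}

From now on we assume that $\beta$ has been modified in this way.

\begin{lem}\label{lem:slow}
For all sufficiently large $T$, the leafwise derivative of $\phi_{-T}$ has norm at most $e^{T/8}$ everywhere.
\end{lem}

\begin{proof}
By Section~\ref{sec:cocycle}, it suffices to show that the leafwise Lyapunov exponents of the backward flow are at most $1/10$ for every ergodic measure. For a Dirac mass at a zero of $X$ this is Lemma~\ref{lem:saddle}. For any other ergodic measure, $X\ne0$ almost everywhere. The flow preserves $X$, so the line spanned by $X$ has exponent $0$ by Poincar\'e recurrence. The two exponents sum to $-1$ because $\phi_{-s}^*\omega=e^{-s}\omega$. So they are $0$ and $-1$.
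\end{proof}

\subsection{A slowly expanding transverse measure}

\begin{prop}\label{prop:measure}
There is a transverse measure $\tau$ with the following property. In every box, after reparameterizing $t$, we have $\tau_x=f(x,t)\,dt$ for a Borel function $f$ that is smooth in $x$. The functions $f$, $1/f$ and each $x$-derivative of $f$ are bounded, and
\[
Xf\le\tfrac23f .
\]
\end{prop}

\begin{proof}
Let $L_q$ be the leaf through $q$ and $d$ the leafwise distance. Integrals over leaves are taken with respect to $\omega$. Call a positive function on a leaf \emph{$c$-tame} if its logarithm is $c$-Lipschitz. We construct a weight $F_q$ on $L_q$ for each $q\in M$ and then average over $q$.

\emph{Step 1: the weights.} By bounded geometry there are constants $c,k_0,k_1>0$ such that $\int_{L_q}e^{-c\,d(p,q)}\,dp\le k_1$ for all $q$, and leafwise balls of radius $r\le1/c$ have area at least $k_0r^2$. Fix $T$ so large that Lemma~\ref{lem:slow} applies and
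\[
e^2k_0^{-1}k_1c^2e^{T/4}\le e^{T/3}.
\]
Put $c'=e^{T/8}c$. For a positive integrable function $F$ on a leaf $L$, define
\[
PF(p)=e^2k_0^{-1}c'^2\int_LF(y)\,e^{-c\,d(p,\phi_{-T}y)}\,dy .
\]
Then $PF$ is $c$-tame, and $\int PF\le e^{T/3}\int F$ by the choice of $T$. Moreover,
\begin{equation}\label{eq:dominate}
F\circ\phi_T\le PF\quad\text{if $F$ is $c$-tame.}
\end{equation}
Indeed, for $y$ in the ball of radius $1/c'$ about $\phi_Tp$ we have $F(y)\ge e^{-1}F(\phi_Tp)$, and $d(p,\phi_{-T}y)\le1/c$ by Lemma~\ref{lem:slow}. This ball has area at least $k_0/c'^2$.

Now set
\[
G_q=\sum_{k\ge0}e^{-kT/2}P^k\big(e^{-c\,d(\cdot,q)}\big).
\]
The series converges in $L^1(L_q)$, with a bound independent of $q$. Its terms are $c$-tame, so $G_q$ is finite and $c$-tame. By \eqref{eq:dominate}, $G_q\circ\phi_T\le PG_q\le e^{T/2}G_q$. Therefore the function
\[
E_q=\int_0^Te^{-s/2}\,G_q\circ\phi_s\,ds
\]
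satisfies
\[
XE_q=\tfrac12E_q+e^{-T/2}G_q\circ\phi_T-G_q\le\tfrac12E_q .
\]
It is $C$-tame and has integral at most $C$, uniformly in $q$.

\emph{Step 2: leafwise smoothing.} Take a finite $C^\infty_\F$ partition of unity $\psi_i$ subordinate to boxes. Let $E_q^i$ be the mollification of $E_q$ in the variable $x$, at scale $\delta$, on the plaques of the $i$th box. By tameness and the regularity of $X$, on the support of $\psi_i$ we have
\[
|E_q^i-E_q|\le C\delta E_q,\qquad XE_q^i\le(\tfrac12+C\delta)E_q .
\]
Put $F_q=\sum\psi_iE_q^i$. Since $\sum X\psi_i=0$, we get $XF_q\le(\frac12+C\delta)F_q$. Fix a small $\delta$. Then in every box, uniformly in $q$,
\begin{equation}\label{eq:weights}
F_q>0,\qquad\int_{L_q}F_q\le C,\qquad|\partial_x^kF_q|\le C_kF_q,\qquad XF_q\le\tfrac23F_q .
\end{equation}
The leafwise distance, extended by $\infty$, is lower semicontinuous on $M\times M$. We have used only continuous leafwise maps, integrals and countable sums, so $F_q(p)$ is Borel in $(p,q)$.

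\emph{Step 3: averaging.} Let $\vol$ be a smooth volume on $M$. For a Borel subset $I$ of an orbit segment of $V$, define
\[
\tau(I)=\int_M\ \sum_{p\in I\cap L_q}F_q(p)\ d\vol(q).
\]
In a box, the value of $F_q$ at a point is at most $C$ times its integral over the plaque through that point. Distinct plaques are disjoint, so each $\tau_x$ is finite by \eqref{eq:weights}. It has no atoms, because a leaf is a countable union of graphs and has volume zero. It is positive on open intervals, because the plaques through an open interval fill an open set. So we may reparameterize $t$ to make $\tau_0=dt$.

By \eqref{eq:weights}, the functions
\[
x\mapsto\frac{\tau_x([t,t'])}{t'-t}\qquad(t<t')
\]
are bounded away from zero and bounded in $C^k(\overline D)$ for every $k$. In particular each $\tau_x$ has a bounded density. By Lebesgue's differentiation theorem, for almost every $t$ these functions converge as $t'\downarrow t$ at every point of a fixed countable dense subset of $D$. By the Arzel\`a--Ascoli theorem they then converge in $C^\infty$. Call the limit $f(\cdot,t)$, and put $f=1$ for the remaining values of $t$. Then $\tau_x=f(x,t)\,dt$. The last inequality in \eqref{eq:weights} passes to the limit because the coefficients of $X$ are continuous in $t$.
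\end{proof}

\subsection{Changing the smooth structure}
In each box define
\[
\sigma(x,t)=\int_0^tf(x,t')\,dt' .
\]
The pair $(x,\sigma)$ is a system of continuous coordinates. The difference $\sigma(x,t_2)-\sigma(x,t_1)$ is the $\tau$-length of an orbit segment, and so does not depend on the box. Thus changes of coordinates have the local form $x'=x'(x)$, $\sigma'=\sigma+c(x)$. Evaluating on one plaque shows that $c$ is smooth. These charts therefore define a new smooth structure on the topological manifold $M$. We call the resulting smooth manifold $N$. The vector field $W=\partial_\sigma$ is globally defined and smooth on $N$, and we write $\Psi^s$ for its flow.

The plaques are smooth graphs in $N$, with slope $b=d_x\sigma(x,t)$. The change of coordinates $(x,t)\mapsto(x,\sigma)$ is bi-Lipschitz and $b$ is Lipschitz in $(x,t)$, so $b$ is Lipschitz in $(x,\sigma)$. From now on we regard $\tau$ as the Lipschitz 1-form
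\[
\tau=d\sigma-b
\]
on $N$. It is characterized by $\ker\tau=T\F$ and $\tau(W)=1$.

Put $\eta=\partial_\sigma b$, which equals $d_xf/f$ almost everywhere. The form $b$ is closed on each plaque. At points where $b$ is differentiable in $(x,\sigma)$, this says that $d_xb=\eta\wedge b$, with $d_x$ now taken at fixed $\sigma$. Hence almost everywhere on $N$,
\begin{equation}\label{eq:eta}
d\tau=\eta\wedge\tau,\qquad|\eta|\le C,\qquad\eta(X)\le\tfrac23 .
\end{equation}
The form $\eta=-\iota_Wd\tau$ is globally defined.

Fix a smooth function $k\ge0$ supported in $[-1,1]$ with integral $1$, and let $k_r(s)=k(s/r)/r$. For a continuous function $v$ put
\[
v_r=\int k_r(s)\,v\circ\Psi^s\,ds .
\]

\begin{lem}\label{lem:convolve}
If $v\in C^1_\F$, then $v_r$ is $C^1$ on $N$, and $v_r\to v$ and $\dF v_r\to\dF v$ uniformly as $r\to0$. If $v$ is defined only on a box, the same holds on compact subsets.
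\end{lem}

\begin{proof}
The value of $v_r$ at the point with coordinates $(x,\sigma_0)$ is
\[
\int k_r\big(\sigma(x,t')-\sigma_0\big)\,f(x,t')\,v(x,t')\,dt' .
\]
This is $C^1$ in $(x,\sigma_0)$ by dominated convergence.

To compute leafwise derivatives, put $w=k_r\big(\sigma(x,t')-\sigma(x,t)\big)f(x,t')$. Then $\int w\,dt'=1$, and $|t'-t|\le Cr$ on the support of $w$. There we also have $|d_x\sigma(x,t')-d_x\sigma(x,t)|\le Cr$, so $|d_xw|\le C/r$ and $\int|d_xw|\,dt'\le C$. Since $\int d_xw\,dt'=0$,
\[
\dF v_r(x,t)=\int w\,d_xv(x,t')\,dt'+\int\big(v(x,t')-v(x,t)\big)\,d_xw\,dt' .
\]
By uniform continuity, the first term tends to $d_xv(x,t)$ and the second to zero, uniformly.
\end{proof}

\begin{prop}\label{prop:diffeo}
For every $\eps>0$ there is a smooth diffeomorphism $h\colon N\to M$ such that $dh(T\F)$ is $\eps$-close to $T\F$. As a homeomorphism of $M$, it is isotopic to the identity through homeomorphisms moving points less than $\eps$.
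\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:convolve} to the coordinate $z$ in each box, and define $h_r(x,\sigma)=(x,z_r(x,\sigma))$, where the target has coordinates $(x,z)$. The coordinates $z$ of two boxes differ by a function of $x$, so for small $r$ these formulas define a global $C^1$ map $h_r\colon N\to M$. As $z$ is strictly increasing in $\sigma$, we have $\partial_\sigma z_r>0$. Thus $h_r$ is a local diffeomorphism.

For $0\le\lambda\le1$, the map $(x,z)\mapsto(x,(1-\lambda)z+\lambda z_r)$ is strictly increasing on each orbit of $V$ and moves points along it by a uniformly small amount. So these maps are homeomorphisms, and they form a small isotopy from the identity to $h_r$.

The images of the plaques under $h_r$ are graphs with slope $\dF z_r$, which converges uniformly to $\dF z=a$. Fix a small $r$, and let $h$ be a smooth map sufficiently $C^1$-close to $h_r$.
\end{proof}

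\subsection{The contact forms}\label{sec:forms}
The leafwise form $\beta$ is a finite sum of terms $v\,dx^j$, where $v\in C^\infty_\F$ is supported in a box. By Lemma~\ref{lem:convolve}, followed by ordinary smoothing, each $v$ is a $C^1_\F$ limit of smooth functions on $N$ supported in the same box. So there is a smooth 1-form on $N$ that restricts on $T\F$ to a form uniformly close to $\beta$, and whose differential restricts to a form uniformly close to $\omega$. Its leafwise Liouville field is then uniformly close to $X$. We rename this smooth form $\beta$ and its Liouville field $X$. Since $\eta$ is bounded, we may assume that
\[
\Omega\coloneqq\tau\wedge d\beta>0\quad\text{everywhere},\qquad\eta(X)\le\tfrac34\quad\text{almost everywhere.}
\]

Next we smooth $\tau$. Take a finite smooth partition of unity $\chi_i$ on $N$ subordinate to the charts $(x,\sigma)$. Let $\tau^i_\delta$ and $\eta^i_\delta$ be the mollifications of $\tau$ and $\eta$ at scale $\delta$ in the $i$th chart. Put $\tau_\delta=\sum\chi_i\tau_\delta^i$ and $\eta_\delta=\sum\chi_i\eta^i_\delta$. Then
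\[
d\tau_\delta=\sum\chi_i\,d\tau_\delta^i+\sum d\chi_i\wedge(\tau^i_\delta-\tau),
\]
and $d\tau_\delta^i$ is the mollification of $\eta\wedge\tau$. Since $\tau$ and $X$ are continuous and $\eta$ is bounded, we have uniformly as $\delta\to0$
\begin{equation}\label{eq:mollify}
\tau_\delta=\tau+o(1),\qquad d\tau_\delta=\eta_\delta\wedge\tau+o(1),\qquad|\eta_\delta|\le C,\qquad\eta_\delta(X)\le\tfrac34+o(1).
\end{equation}

The following computation is that of \cite{Zun} and \cite[\S4.2]{Mas24}, with error terms.

\begin{prop}\label{prop:forms}
If $K$ is large and $\delta$ is small depending on $K$, then
\[
\alpha_\pm=\beta\pm K\tau_\delta
\]
is a Liouville pair on $N$, and $d\alpha_\pm>0$ on $T\F$. The plane fields $\ker\alpha_\pm$ converge uniformly to $T\F$ as $K\to\infty$.
\end{prop}

\begin{proof}
Put $\lambda=\eta_\delta(X)$. On $T\F$ we have $\beta=\iota_Xd\beta$, so $\beta\wedge\eta_\delta=-\lambda\,d\beta$ there. Hence $\beta\wedge\eta_\delta\wedge\tau=-\lambda\Omega$. For fixed $K$, as $\delta\to0$, \eqref{eq:mollify} gives
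\begin{align*}
d\alpha_\pm|_{T\F}&=d\beta|_{T\F}+o(1),\\
\alpha_\pm\wedge d\alpha_\pm&=\beta\wedge d\beta\pm K(1-\lambda)\Omega+o(1),\\
\alpha_+\wedge d\alpha_--\alpha_-\wedge d\alpha_+&=2K(1+\lambda)\Omega+o(1).
\end{align*}
So for small $\delta$ we have $d\alpha_\pm>0$ on $T\F$, and
\[
\pm\alpha_\pm\wedge d\alpha_\pm\ge\big(K(1-\lambda)-C\big)\Omega,
\]
where $1-\lambda\ge1/5$ and $C$ is independent of $K$. The right side is positive for large $K$. Since $e^{2s}+e^{-2s}\ge2$, the left side of \eqref{eq:pair} is then at least $(4K-2C-o(1))\Omega>0$. Finally, $\pm\alpha_\pm/K\to\tau$ uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (3) implies (2), and Section~\ref{sec:measures} shows that (2) implies (1). Assume (1). Choose $h$ as in Proposition~\ref{prop:diffeo} for $\eps/2$, and set $\F'=h(\F)$. With $h$ fixed, take $K$ large in Proposition~\ref{prop:forms}. The forms $h_*\alpha_\pm$ are a Liouville pair on $M$ whose Reeb flows are transverse to $\F'$. Their kernels are as close to $T\F'$ as we wish.
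\end{proof}

\subsection{Uniquely integrable foliations}
To avoid moving $\F$, we smooth the identity in the other direction, from $M$ to $N$. For this we approximate the functions $K\sigma$ by an infimum over paths, a technique familiar from the construction of smooth time functions (compare \cite{FS}).

\begin{lem}\label{lem:time}
Suppose that $T\F$ is uniquely integrable. Let $U'$ be a compact subset of a box $U$, and let $\eps,L>0$. For every sufficiently large $K$ there is a function $u$, smooth in $(x,z)$ near $U'$, such that on $U'$
\[
|u-K\sigma|\le2\eps,\qquad|\dF(u-K\sigma)|\le2\eps,\qquad\partial_zu\ge L-2\eps .
\]
\end{lem}

\begin{proof}
We use the Euclidean metric in the coordinates $(x,z)$. In these coordinates $\sigma$ is a continuous function and $b=b_1dx^1+b_2dx^2$ is a continuous 1-form. Its restriction to $T\F$ is $\dF\sigma$. For a Lipschitz path $\gamma$ in $\overline U$ from $q$ to $p$, define
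\[
E(\gamma)=\sigma(q)-\sigma(p)+\int_\gamma b,\qquad R(\gamma)=\int\max\big(\theta(\dot\gamma),0\big)\,ds .
\]

Suppose that $R(\gamma)=0$. Writing $\gamma=(x(s),z(s))$, this means $\dot z\le a(x,z)\dot x$ almost everywhere. We claim that $t\circ\gamma$ is nonincreasing. Given $s_0$, Carath\'eodory's existence theorem provides a solution of
\[
\dot y=a\big(x,\max(y,z)\big)\dot x,\qquad y(s_0)=z(s_0),
\]
for $s$ slightly larger than $s_0$. We have $\dot y\ge\dot z$ wherever $y<z$, so $y\ge z$ throughout. Hence $(x,y)$ is tangent to $T\F$, and by unique integrability it lies in the plaque of $\gamma(s_0)$. So $\gamma$ lies weakly below that plaque for these $s$, and the claim follows.

Now subdivide $\gamma$ finely, and on each piece change first $x$ and then $t$. The changes in $x$ contribute a Riemann sum for $\int_\gamma b$, and we obtain
\[
E(\gamma)\ge(\inf f)\big(t(q)-t(p)\big).
\]
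Thus $R(\gamma)=0$ implies $E(\gamma)\ge0$. Equality forces $\gamma$ to lie in a plaque, and then $\int_\gamma\theta=0$.

Let $\Gamma$ be the compact space of 1-Lipschitz paths $[0,1]\to\overline U$. On $\Gamma$, the functions $E$ and $\int_\gamma\theta$ are continuous and $R$ is lower semicontinuous. By the previous paragraph and compactness, for all large $K$ we have $KE+L\int_\gamma\theta>-\eps$ on $\Gamma\cap\{R=0\}$. For each such $K$, compactness then gives $\Lambda>0$ such that
\[
J(\gamma)\coloneqq KE(\gamma)+L\int_\gamma\theta+\Lambda R(\gamma)>-\eps\quad\text{for all }\gamma\in\Gamma .
\]
The function $J$ is additive under concatenation. Cutting a path into pieces of length $1$ and a shorter remainder shows that $J(\gamma)+\eps\len(\gamma)\ge-\eps$ for every Lipschitz path in $\overline U$.

Define
\[
u_0(p)=K\sigma(p)+\inf\big\{J(\gamma)+\eps\len(\gamma):\gamma\text{ ends at }p\big\}.
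\]
Then $K\sigma-\eps\le u_0\le K\sigma$. Appending short segments to paths shows that $u_0$ is locally Lipschitz in $U$, and that at almost every point
\[
du_0(v)\le Kb(v)+L\theta(v)+\Lambda\max(\theta(v),0)+\eps|v|\quad\text{for all }v .
\]
Taking $v=-\partial_z$ gives $\partial_zu_0\ge L-\eps$. Taking $\pm v\in T\F$ gives $|du_0(v)-Kb(v)|\le\eps|v|$. Since $T\F$ and $b$ are continuous, a sufficiently fine mollification of $u_0$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Fix a finite smooth partition of unity $\psi_i$ on $M$ subordinate to boxes, with coordinates $\sigma_i$. Let $0<\eps<1$, let $L$ be large, and let $K$ be large depending on both. Choose $u_i$ on the support of $\psi_i$ by Lemma~\ref{lem:time}. In what follows, constants do not depend on $\eps$, $L$ or $K$. Put
\[
\zeta=\sum_i\psi_i\,(u_i/K-\sigma_i),\qquad g(p)=\Psi^{\zeta(p)}(p).
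\]
In the $j$th box, $g\colon M\to N$ is given by $(x,z)\mapsto(x,\tilde\sigma)$, where
\[
\tilde\sigma=\sigma_j+\zeta=\sum_i\psi_i\,(u_i/K+\sigma_j-\sigma_i).
\]
This is smooth, because $\sigma_j-\sigma_i$ is locally a smooth function of $x$. Using $\sum\partial_z\psi_i=0$, we find
\[
|\zeta|+|\dF\zeta|\le C\eps/K,\qquad\partial_z\tilde\sigma\ge(L-C)/K .
\]
In particular $g$ is an orientation-preserving local diffeomorphism. With $\alpha_\pm$ as in Proposition~\ref{prop:forms}, the forms $g^*\alpha_\pm$ are therefore a Liouville pair on $M$.

The restriction of $dg$ to $T\F$ is bounded. On $T\F$,
\[
g^*\tau=\dF\zeta+b(x,\sigma_j)-b(x,\sigma_j+\zeta)=O(\eps/K),
\]
because $b$ is Lipschitz. Likewise $g^*d\beta=d\beta+O(\eps/K)$ on $T\F$. Combining this with \eqref{eq:mollify}, and letting $\delta\to0$ with $K$ and $g$ fixed, we obtain
\[
d(g^*\alpha_\pm)|_{T\F}=d\beta|_{T\F}+O(\eps)+o(1),\qquad g^*\alpha_\pm|_{T\F}=O(1),
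\]
\[
\pm g^*\alpha_\pm(V)=\pm\alpha_\pm(W)\,\partial_z\tilde\sigma\ge\tfrac12(L-C).
\]
Fix $\eps$ small. Then the Reeb flows of $g^*\alpha_\pm$ are transverse to $\F$, and their kernels are within $O(1/L)$ of $T\F$. Since $L$ is arbitrary, this proves the theorem.
\end{proof}

\section{An obstruction for hypertaut foliations}

We now prove Theorem~\ref{thm:counter}. The obstruction is a 2-current tangent to $T\F$ whose boundary is negatively transverse to $T\F$. No compact surface can do this, but a limit of surfaces with finer and finer helicoidal boundaries can.

Let $\pi\colon M\to B$ be a circle bundle of Euler number $\pm3$ over a closed oriented surface of genus $3$. Since $3\le|\chi(B)|$, it has a smooth foliation $\F_{-1}$ transverse to the fibres \cite{Woo}. Choose three disjoint discs in $B$, and a metric on $B$ making them Euclidean unit discs. Near each disc, trivialize the bundle so that $\F_{-1}$ is horizontal, with fibre coordinate $z\in\R/\Z$. Write $\varphi\in\R/\Z$ for the counterclockwise angular coordinate about the centre of a disc.

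For a suitable orientation of the fibres, there is a section $S_0$ over the complement of the three open discs that is given by $z=\varphi$ near each boundary circle. Orient $M$ by the fibres and the base. Let $V$ be a positive vector field along the fibres, equal to $\partial_z$ near the discs.

Two planes transverse to $V$ at a point are the kernels of covectors taking the value $1$ on $V$. The difference of these covectors comes from $B$, and we use its norm as the distance between the planes. Over the discs, \emph{slope} means distance from the horizontal.

\begin{lem}\label{lem:flatten}
Let $\G$ be a smooth foliation and $S$ a compact embedded surface, both transverse to $V$, and let $\delta>0$. There is a diffeomorphism $\psi$ that preserves each fibre, is $\delta$-close to the identity and is supported within $\delta$ of $S$, such that $|T\psi(\G)-TS|\le\delta$ along $S$, and at every point $p$
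\[
|T\psi(\G)-T\G|\le\delta+\sup\big\{|T\G-TS|(q):q\in S,\ \operatorname{dist}(p,q)\le\delta\big\}.
\]
The supremum of the empty set is taken to be $0$.
\end{lem}

\begin{proof}
Enlarge $S$ very slightly to $S^+$. The flow of $V$ gives coordinates $(y,\zeta)$ on a thin neighbourhood of $S^+=\{\zeta=0\}$. Write $T\G=\ker(d\zeta-m)$. Let $\chi\colon S^+\to[0,1]$ equal $1$ on $S$ and vanish near $\partial S^+$. Let $\kappa$ be a diffeomorphism of $\R$ with $\kappa(0)=0$, $0<\kappa'\le2$ and $\kappa'(0)$ very small, which is the identity outside a very short interval about $0$. Put
\[
\psi(y,\zeta)=\big(y,\ \zeta+\chi(y)(\kappa(\zeta)-\zeta)\big).
\]
At the point $\psi(y,\zeta)$, the form $m$ is replaced by
\[
\big(1+\chi(\kappa'-1)\big)\,m(y,\zeta)+(\kappa(\zeta)-\zeta)\,d\chi .
\]
On $S$ this is $\kappa'(0)m$. In general $|\chi(\kappa'-1)|\le1$, and $\kappa(\zeta)-\zeta$ is as small as we wish. Both estimates follow.
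\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
\emph{Construction.} In the unit disc, the four discs of radius $1/3$ centred at $(\pm\frac12,0)$ and $(0,\pm\frac12)$ are disjoint and lie in $\{r<0.9\}$. Let $Y$ be the complement of their interiors in $\{r\le0.9\}$. Fix a smooth map $w\colon Y\to\R/\Z$ that equals $4\varphi$ near the outer boundary, and equals the angular coordinate of each small disc near the boundary of that disc.

Repeating this pattern inside the three discs of $B$ gives $3\cdot4^k$ \emph{discs of level $k$}, each of radius $3^{-k}$. Let $B_k$ be the complement of their interiors, and put $\rho=3/4$. We construct embedded surfaces $S_k$ and smooth foliations $\F_k$, all transverse to $V$, with the following properties.
\begin{enumerate}
\item[(a)] $S_k$ is a $4^k$-sheeted cover of $B_k$. Near the boundary of each disc of level $k$ it is the helicoid $4^kz=\varphi$.
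\item[(b)] $|T\F_k-TS_k|\le\rho^k$ along $S_k$.
\item[(c)] $\F_k$ has slope at most $\rho^k$ over the discs of level $k$, and is horizontal near the discs of level $k+1$.
\end{enumerate}

Given $S_k$ and $\F_{k-1}$, apply Lemma~\ref{lem:flatten} with a very small $\delta$ and set $\F_k=\psi_k(\F_{k-1})$. This gives (b). It also gives (c), because $\F_{k-1}$ is horizontal near the discs of level $k$, and the helicoid has slope $\rho^k/2\pi$ along $\partial S_k$.

Given $S_k$ and $\F_k$, define $S_{k+1}$ as follows. Over $B_k$, take the four translates of $S_k$ under the flow of $V$ for the times $j\delta'$, where $j=0,1,2,3$. Choose $\delta'$ so small that they are disjoint and that their tangent planes are within $2\rho^k$ of $T\F_k$. Over each disc of level $k$, rescaled to the unit disc, continue them by
\[
4^kz=\varphi+j\lambda(r)\quad\text{for }0.9\le r\le1,\qquad 4^{k+1}z=w\quad\text{over }Y .
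\]
Here $\lambda$ is monotone, has derivative bounded independently of $k$, equals $4^k\delta'$ near $r=1$, and equals $1/4$ near $r=0.9$. The pieces fit together, because near $r=0.9$ the union of the four helicoids is $\{4^{k+1}z=4\varphi\}$. So (a) holds for $S_{k+1}$.

The new pieces have slope at most $C\,4^{-k}3^k=C\rho^k$, with $C$ independent of $k$. By (c), $|TS_{k+1}-T\F_k|\le C\rho^k$ along all of $S_{k+1}$. Lemma~\ref{lem:flatten} then gives
\[
|T\F_{k+1}-T\F_k|\le C\rho^k\quad\text{everywhere.}
\]

Thus the plane fields $T\F_k$ converge uniformly to a continuous plane field transverse to $V$. If each $\psi_k$ is chosen close enough to the identity, given the earlier ones, the compositions $\psi_k\circ\dots\circ\psi_0$ converge uniformly to a homeomorphism $\psi$. Plaques are graphs over discs in $B$, and they converge together with their first derivatives. So $\F=\psi(\F_{-1})$ is a $C^0$ foliation transverse to the fibres, and
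\begin{equation}\label{eq:tangent}
|T\F-TS_k|\le C\rho^k\quad\text{along }S_k .
\end{equation}
The pullback of an area form of $B$ is positive on $T\F$. It is exact because the Euler number is nonzero. Hence $\F$ is hypertaut.

\emph{The obstruction.} We show that no positive contact structure transverse to the fibres has a Reeb flow transverse to $\F$. Since $T\F$ is transverse to the fibres, this will prove the theorem.

Suppose that $\alpha$ is a contact form violating this claim. Replacing $\alpha$ by $-\alpha$ if necessary, we have $\alpha(V)>0$. The kernel of $\pi^*\colon H^2(B;\Z)\to H^2(M;\Z)$ is $3\Z$, and $\chi(B)=-4$. So $T\F\cong\pi^*TB$ has nonzero Euler class, and $\alpha|_{T\F}$ vanishes at some point. At that point $T\F=\ker\alpha$, so $d\alpha$ is positive on $T\F$ there. As $d\alpha$ is nowhere zero on $T\F$, it is positive on $T\F$ everywhere.

Orient $S_k$ by its projection to $B$. By (a) and \eqref{eq:tangent},
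\[
4^{-k}\int_{S_k}d\alpha\ge-C\rho^k .
\]
On the other hand, $\partial S_k$ has $3\cdot4^k$ components. Each runs $4^k$ times clockwise around a disc of level $k$ and once negatively around the fibre. The helicoid $4^kz=\varphi$ joins it to the fibre over the centre of the disc, and has area $O(4^k9^{-k}+3^{-k})=o(1)$. Let $c>0$ be the minimum of the integrals of $\alpha$ over the fibres. Applying Stokes' theorem to these helicoids gives
\[
4^{-k}\int_{\partial S_k}\alpha\le-3c+o(1).
\]
For large $k$, the two inequalities contradict Stokes' theorem on $S_k$.
\end{proof}

\section{Questions}

\begin{itemize}
\item Is every co-oriented taut $C^0$ foliation of $M\not\cong S^1\times S^2$ a limit of hypertight contact structures? Corollary~\ref{cor:approx} says yes when there is no invariant transverse measure. We have not proved it in the remaining case, where Corollary~\ref{cor:CH} gives a hypertight contact structure that need not be close to the given foliation.

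\item We only know that the leaves in Theorem~\ref{thm:counter} are $C^1$. The leaves in Example~\ref{ex:phantom} are smooth, but that foliation is not hypertaut. Can the isotopy be omitted for hypertaut foliations with smooth leaves?

\item Let $\F$ be a codimension one foliation of a closed $(2n+1)$-manifold, and suppose that some exact 2-form is symplectic on the leaves. Is $\F$ transverse to a Reeb flow, at least after an isotopy? Lemmas~\ref{lem:saddle} and~\ref{lem:slow} use that the leaves are surfaces, and we do not know a substitute for them when $n>1$.
\end{itemize}

\end{document}
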